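\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}
\def\qed{\hfill $\diamond$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pf}{\noindent\textbf{Proof.} }

\begin{document}

\title{Strategic Measures, Partial Convexity and the Efficient Solution of Witsenhausen's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Witsenhausen's problem is the standard example of a non-convex team, and its discrete version is NP-hard. We show that with Gaussian measurement noise it can nevertheless be solved globally and efficiently. Suppose that the initial state has a positive, efficiently computable analytic density on a bounded interval, such as a uniform or truncated Gaussian density. Then the optimal cost can be computed to $n$ binary digits in time polynomial in $n$, together with explicit policies that are $2^{-n}$-optimal among all measurable policies. For the Gaussian initial state of the original counterexample, the same algorithm reaches accuracy $\varepsilon$ in time $(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$, for all fixed values of the parameters. Behind these results is the fact that, for a bounded initial state, the non-convexity is finite dimensional: as a function of the law of the first action, the cost is strictly convex once finitely many moments are fixed. The algorithm keeps a number of variables that does not depend on the accuracy, eliminates the others through a holomorphic fixed point equation, and treats what remains by real algebraic geometry.
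\end{abstract}

\noindent\textbf{Key words.} Decentralized control, Witsenhausen's counterexample, strategic measures, convex analysis, computational complexity.

\noindent\textbf{AMS subject classifications.} 93E20, 93A14, 90C26, 68Q25.

\section{Introduction}

The classical solvable cases of team theory are convex. Radner \cite{Radner} solved static quadratic Gaussian teams, and Ho and Chu \cite{HoChu} reduced partially nested teams to static ones. Witsenhausen \cite{Wit68} showed, with two decision makers and scalar signals, that linear policies can fail outside this class. His example has been the test case for decentralized control ever since.

Y\"uksel and Saldi \cite{YS} studied when a team problem, and the set of its strategic measures, is convex. One of their motivations is computational, since convexity allows local conditions to certify a global optimum. They observe that Witsenhausen's problem is not convex. This leaves a basic question: can the global optimum of such a problem be found efficiently all the same?

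The known complexity results point to a negative answer. Papadimitriou and Tsitsiklis \cite{PT} proved that a discrete version of the problem is NP-complete, and Olshevsky \cite{Ol} proved that it is hard to approximate. For Gaussian noise, many numerical methods have been proposed (see, e.g., \cite{BPZ,LLH,LMS,TT}), but they do not certify global optimality. Grover, Park and Sahai \cite{GPS} obtained policies within a constant factor of the optimum. Saldi, Y\"uksel and Linder \cite{SYL} proved that finite models are asymptotically optimal; searching such a model takes time exponential in its number of cells. On the structural side, Wu and Verd\'u \cite{WV} recast the problem as one of optimal transport and showed that the optimal first policy has a real analytic left inverse. Recently Lu and Li \cite{LuLi} determined when affine policies are optimal. To our knowledge, no earlier algorithm has been shown to reach accuracy $\varepsilon$ in less than exponential time in a power of $1/\varepsilon$.

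The paper makes two contributions.
\begin{itemize}
\item The main one is an algorithm (Theorem \ref{main}). For a bounded initial state with an analytic density, it finds the optimal cost and nearly optimal policies in time polynomial in $\log(1/\varepsilon)$ (Corollary \ref{bounded}). For the original counterexample it runs in time $(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$ (Corollary \ref{gauss}). No uniqueness or non-degeneracy of the optimum is assumed.
\item The second explains why this is possible. For a bounded initial state, the problem is strictly convex after finitely many linear functionals of the strategic measure are fixed (Theorem \ref{convex}), and the optimal first policy has an explicitly bounded number of analytic pieces (Theorem \ref{structure}).
\end{itemize}

The exponents in our running times are large, so these results concern complexity and do not give a practical method. For the untruncated Gaussian state we do not reach time polynomial in $1/\varepsilon$.

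Several ingredients are borrowed. The transport formulation and the analytic left inverse come from \cite{Wit68,WV}. Slaving high modes to low ones is the Lyapunov--Schmidt method, and is close to the determining modes of Foias and Prodi \cite{FP}. That an analytic function of one variable can be maximized in time polynomial in the number of digits is known in computable analysis \cite{KMRZ}. The difficulties here are that the unknown is a function, that it may jump, and that the conditional mean divides by densities which can be arbitrarily small.

The rest of this section fixes the model and quotes three results. Section \ref{sec:measures} treats convexity and the structure of optimal solutions. Section \ref{sec:alg} gives the algorithm, and Section \ref{sec:cor} applies it to bounded and to Gaussian initial states.

\subsection{Witsenhausen's problem as a sequential team}

The first decision maker observes an initial state $y^1$ with density $\rho$ and chooses $u^1=\gamma(y^1)$. The second observes $y^2=u^1+w$, where $w$ is an independent standard Gaussian variable, and chooses $u^2=\delta(y^2)$. The policies $\gamma,\delta$ are arbitrary Borel functions. For a given $k>0$,
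\[
J(\gamma,\delta)=\E\big[k^2(u^1-y^1)^2+(u^1-u^2)^2\big],\qquad J^*=\inf_{\gamma,\delta}J(\gamma,\delta).
\]
Taking both policies to be the identity gives $J^*\le1$. Independent randomization does not lower $J^*$ \cite{YS}.

Let $\varphi$ be the standard Gaussian density and put $\psi_\delta(x)=\int(x-\delta(y))^2\varphi(y-x)\,dy$. Then
\begin{equation}\label{cost}
J(\gamma,\delta)=\int\big[k^2(\gamma(s)-s)^2+\psi_\delta(\gamma(s))\big]\rho(s)\,ds .
\end{equation}
If $u^1$ has law $Q$, the best second policy is the conditional mean
\[
\delta_Q(y)=\frac{\int x\,\varphi(y-x)\,Q(dx)}{\int\varphi(y-x)\,Q(dx)} .
\]
We write $\psi_Q$ for $\psi_{\delta_Q}$.

\subsection{Supporting results}

\begin{fact}[Witsenhausen \cite{Wit68}; see also \cite{WV}]\label{exist}
If $y^1$ has finite variance, an optimal pair of policies exists.
\end{fact}

\begin{fact}[Renegar {\cite[Theorem 1.1]{Ren}}]\label{renegar}
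Consider a sentence $\exists\theta\in\mathbb R^a\ \forall x\in\mathbb R\ \mathcal B(\theta,x)$. Here $\mathcal B$ is a Boolean formula in the signs of $M$ integer polynomials of degree at most $d$, where $d\ge2$, with coefficients of at most $B$ bits. Its truth can be decided in $(Md)^{O(a)}$ bit operations, times a polynomial in $B$ and in the length of $\mathcal B$.
\end{fact}

\begin{fact}[{\cite[Theorem 5.1]{TW}}]\label{trap}
Let $\chi$ be holomorphic in the strip $|\mathrm{Im}\,y|<a$ and tend to zero uniformly at infinity there. Suppose that the integral of $|\chi|$ along each horizontal line in the strip is at most $M$. Then for $\tau>0$,
\[
\Big|\tau\sum_{i\in\mathbb Z}\chi(i\tau)-\int_{\mathbb R}\chi\Big|\le\frac{2M}{e^{2\pi a/\tau}-1}.
\]
\end{fact}

\section{Strategic Measures, Partial Convexity, and the Structure of Optimal Policies}\label{sec:measures}

In this section and the next, $\rho$ is a probability density on $I=[-L,L]$, and $R\ge2$ is an integer with
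\begin{equation}\label{R1}
R\ \ge\ 2L+\frac2k\Big(2L+2+\frac1k\Big).
\end{equation}
In particular $R\ge2L$ and $R\ge4/k$. The letter $C$ denotes absolute constants.

Fix an optimal pair $(\gamma^*,\delta^*)$. Let $Q^*$ be the law of $\gamma^*(y^1)$. We may take $\delta^*=\delta_{Q^*}$, and we put $\psi=\psi_{Q^*}$. For $s\in I$, let $M(s)$ be the set of minimizers over $\mathbb R$ of $x\mapsto k^2(x-s)^2+\psi(x)$. Adding the two inequalities that express minimality gives
\begin{equation}\label{mono}
(x-x')(s-s')\ge0\qquad\text{for }x\in M(s),\ x'\in M(s').
\end{equation}

\subsection{The range of an optimal policy}

\begin{lem}\label{range}
Each $M(s)$ is a non-empty subset of $[-R/2,R/2]$, and $\gamma^*(s)\in M(s)$ for $\rho$-almost every $s$. Consequently $Q^*$ is supported in $[-R/2,R/2]$ and $|\delta^*|\le R/2$.
\end{lem}

\pf Since $J^*\le1$, the $L^2$ norm of $u^1$ is at most $L+1/k$. Given $y^2=y$, the law of $u^1$ is $Q^*$ reweighted by a decreasing function of $(y-x)^2$. By Chebyshev's association inequality, this does not increase the mean of $(y-x)^2$. Hence
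\[
|\delta^*(y)-y|\le\Big(\int(y-x)^2Q^*(dx)\Big)^{1/2}\le|y|+L+\frac1k .
\]
So $\psi$ is finite, continuous and non-negative, and $M(s)$ is non-empty and compact. For $s\in I$,
\[
\sqrt{\psi(s)}\le\|w\|_2+\|\delta^*(s+w)-(s+w)\|_2\le2L+2+\frac1k .
\]
Every $x\in M(s)$ satisfies $k|x-s|\le\sqrt{\psi(s)}$, so $|x|\le R/2$ by (\ref{R1}). The map $s\mapsto\min M(s)$ is monotone by (\ref{mono}), hence Borel. By (\ref{cost}) it would improve on $\gamma^*$ unless $\gamma^*(s)\in M(s)$ almost everywhere. \qed

\subsection{Convexity up to finitely many moments}

Among the strategic measures under which $u^1$ has law $Q$, the least cost is
\[
\mathcal J(Q)=k^2W_2^2(\rho,Q)+\int\psi_Q\,dQ ,
\]
where $W_2$ is the quadratic Wasserstein distance \cite{WV}. By Lemma \ref{range}, $J^*$ is the minimum of $\mathcal J$ over the probability measures on $[-R,R]$. The first term is convex in $Q$ and the second is concave. The next result shows that the first dominates in all but finitely many directions.

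\begin{thm}\label{convex}
Let $\rho$ be bounded and let $r\ge CR^2+\log^+\|\rho\|_\infty$ be an integer. Then $\mathcal J$ is strictly convex on every set of probability measures on $[-R,R]$ whose first $r$ moments are prescribed. In particular, an optimal solution is determined by the first $r$ moments of $u^1$.
\end{thm}

\pf Let $Q_0\ne Q_1$ have the same first $r$ moments, and let $Q_t=(1-t)Q_0+tQ_1$. Write $\Phi$ for distribution functions and put $V=\Phi_{Q_1}-\Phi_{Q_0}$.

The monotone coupling attains $W_2$. Since $u^1=R-\int_{-R}^R1_{\{u^1\le x\}}dx$, under this coupling
\[
\E[y^1u^1]=R\,\E[y^1]-\int_{-R}^RK(\Phi_Q(x))\,dx,\qquad K(u)=\int_0^u\Phi_\rho^{-1}.
\]
In the sense of distributions $K''\ge1/\|\rho\|_\infty$. So the second derivative of $t\mapsto k^2W_2^2(\rho,Q_t)$ is at least $2k^2\|V\|_2^2/\|\rho\|_\infty$.

Let $A_t(y)$ and $B_t(y)$ be the numerator and denominator of $\delta_{Q_t}(y)$. Then $\int\psi_{Q_t}dQ_t=\int x^2dQ_t-\int A_t^2/B_t\,dy$. Its second derivative in $t$ is
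\begin{equation}\label{second}
-2\int\frac1{B_t(y)}\Big(\int\chi_y\,d(Q_1-Q_0)\Big)^2dy,\qquad\chi_y(x)=(x-\delta_{Q_t}(y))\,\varphi(y-x).
\end{equation}
On the complex disc $|x|\le4R$ we have $|\chi_y|\le5R\,\varphi(y)e^{4R|y|+8R^2}$. Subtract from $\chi_y$ its Taylor polynomial of degree $r$, which does not change the inner integral. By Cauchy's estimates, the derivative of the remainder is at most $5\cdot2^{-r}\varphi(y)e^{4R|y|+8R^2}$ on $[-R,R]$. After an integration by parts, the inner integral is at most this quantity times $\sqrt{2R}\,\|V\|_2$. Also $B_t(y)\ge\varphi(y)e^{-R|y|-R^2/2}$. Hence (\ref{second}) is at least $-4^{-r}e^{CR^2}\|V\|_2^2$. Since $k\ge4/R$, the sum of the two second derivatives is positive for $r$ as stated. \qed

\begin{remark}
The non-convexity noted in \cite{YS} is thus confined to a finite dimensional problem. A grid search over the moments would still take time exponential in the number of digits. To avoid it we need an algebraic description of the optimum, which we now prepare.
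\end{remark}

\subsection{Analytic structure of an optimal policy}

We will use the following consequence of Cauchy's estimate and of $k\ge4/R$. For an entire function $\Psi$,
\begin{equation}\label{growth}
\sup_{|z|\le8R}|\Psi(z)|\le400R^2e^{32R^2}\quad\Longrightarrow\quad\sup_{|z|\le7R}\Big|1+\frac{\Psi''(z)}{2k^2}\Big|\le e^{40R^2}.
\end{equation}

\begin{thm}\label{structure}
The function $S(z)=z+\psi'(z)/(2k^2)$ is entire, and $|S'|\le e^{40R^2}$ on $|z|\le7R$. Moreover:
\begin{itemize}
\item[(i)] $S'=qF$, where $q$ is a real polynomial of degree $\nu\le58R^2$, monic in the variable $z/R$, with all its zeros in $|z|\le2R$. The function $F$ is entire and $|F|\ge e^{-900R^2}$ on $|z|\le R$.
\item[(ii)] There are $m\le\nu+1$, points $-L=s_0<\dots<s_m=L$ and points $\alpha_1<\beta_1<\dots<\alpha_m<\beta_m$ in $[-R/2,R/2]$ such that $S$ is an increasing bijection from $[\alpha_j,\beta_j]$ onto $[s_{j-1},s_j]$. On these intervals $x\in M(S(x))$. The policy $\gamma^*$ is almost everywhere the inverse of these bijections, and $Q^*$ has density $\rho(S)S'$ on their domains.
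\end{itemize}
\end{thm}

\pf Since $|\delta^*|\le R/2$, the function $\psi$ is entire and $|\psi(z)|\le(|z|+R/2)^2e^{(\mathrm{Im}\,z)^2/2}$. So (\ref{growth}) gives the bound on $S'$.

(i) We have $\psi(\pm R)\ge R^2/4\ge\psi(0)$. Hence $\psi''(x_0)\ge0$, that is $S'(x_0)\ge1$, for some $x_0\in[-R,R]$. Let $z_1,\dots,z_\nu$ be the zeros of $S'$ in $|z|\le2R$, with multiplicity. They lie within $3R$ of $x_0$. Jensen's formula on the disc of radius $6R$ about $x_0$ gives $\nu\log2\le40R^2$, so $\nu\le58R^2$.

Put $q(z)=\prod_j\big((z-z_j)/R\big)$ and $F=S'/q$. The zeros are symmetric under conjugation, so $q$ is real. Since $|q|\ge1$ on $|z|=4R$, we have $|F|\le e^{40R^2}$ on $|z|\le4R$. Also $|F(x_0)|\ge3^{-\nu}\ge e^{-64R^2}$. The function $40R^2-\log|F|$ is therefore non-negative and harmonic in $|z|<2R$, and is at most $104R^2$ at $x_0$. By Harnack's inequality it is at most $9\cdot104R^2$ on $|z|\le R$. This proves (i).

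(ii) The set $X=\bigcup_{s\in I}M(s)$ is compact. If $x\in M(s)$, the first order condition gives $S(x)=s$. By (\ref{mono}), $S$ is a non-decreasing map from $X$ onto $I$. It takes equal values at the two ends of each bounded interval complementary to $X$, since otherwise it would miss a value. By Rolle's theorem each such interval contains a zero of $S'$. So $X$ has at most $\nu+1$ components.

Discard the components that are single points. On each remaining component $S$ is strictly increasing, because it is analytic and not constant. The images of these components tile $I$. For $s$ other than their endpoints, $M(s)$ is a single point. Lemma \ref{range} and a change of variables finish the proof. \qed

\section{A Polynomial-Time Algorithm}\label{sec:alg}

From now on $\rho$ is a polynomial on $I$, and we require in addition to (\ref{R1}) that
\begin{equation}\label{R2}
|\rho(z)-\rho(s)|\le\rho(s)/8\qquad\text{for }s\in I,\ z\in\mathbb C,\ |z-s|\le e^{-R^2}.
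\end{equation}
If $\rho$ is positive on $I$, this holds for all large $R$.

\begin{thm}\label{main}
There is a deterministic algorithm with the following properties. Its input consists of positive rationals $k,L$, a polynomial $\rho$ with rational coefficients that is a probability density on $I$, an integer $R\ge2$ satisfying (\ref{R1}) and (\ref{R2}), and an integer $n\ge1$. Let $N$ be $n+R$ plus the bit length of $k$, $L$ and the list of coefficients of $\rho$.

In $N^{O(R^2)}$ bit operations the algorithm returns a rational number $\tilde J$, an integer $Y$, and rational polynomials $\tilde\psi,\tilde A,\tilde B$, of total length $N^{O(1)}$, with $\tilde B>0$ on $[-Y,Y]$. The policies
\[
\tilde\gamma(s)=\min\ \mathop{\rm argmin}_{|x|\le R}\big[k^2(x-s)^2+\tilde\psi(x)\big],\qquad
\tilde\delta(y)=\frac{\tilde A(y)}{\tilde B(y)}\,1_{\{|y|\le Y\}}
\]
satisfy $|\tilde\delta|\le2R$, and
\[
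|\tilde J-J^*|\le2^{-n},\qquad J(\tilde\gamma,\tilde\delta)\le J^*+2^{-n}.
\]
The constants in the exponents are absolute.
\end{thm}

To prove the theorem we build a family of policies, indexed by $O(R^2)$ real parameters, which contains a nearly optimal one. The cost will be approximated on this family by a rational function of degree $N^{O(1)}$, and Fact \ref{renegar} will then apply.

We work with precision $\ell=n+C_0R^2+2\lceil\log_2(1+k)\rceil$, where the absolute integer $C_0$ is chosen at the end. We call a quantity \emph{negligible} if its modulus is at most $(1+k)^2e^{CR^2}2^{-\ell}$, with $C$ independent of $C_0$.

\subsection{A rational formula for the response of the second decision maker}

Put $Y=8R+\ell$ and $\tau=1/(R\ell)$, and let $y_i=i\tau$ run over the multiples of $\tau$ in $[-Y,Y]$. Take a rational polynomial $\kappa(y,z)$ such that
\[
\Big|\frac{\kappa(y,z)}{\varphi(y-z)}-1\Big|\le2^{-\ell}\qquad\text{for }y\in[-Y,Y],\ z\in\mathbb C,\ |z|\le8R .
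\]
It suffices to use a Taylor polynomial of the exponential of degree $O(Y^2)$ and a rational approximation of $(2\pi)^{-1/2}$. For a complex measure $Q$ on $[-R,R]$ define, when the denominators do not vanish,
\begin{equation}\label{Psi}
\begin{gathered}
A_Q(y)=\int x\,\kappa(y,x)\,Q(dx),\qquad B_Q(y)=\int\kappa(y,x)\,Q(dx),\qquad d_Q=\frac{A_Q}{B_Q},\\
\Psi_Q(z)=\tau\sum_i\big(z-d_Q(y_i)\big)^2\kappa(y_i,z).
\end{gathered}
\end{equation}
Thus $\Psi_Q$ is a polynomial of degree at most $D:=\deg\kappa+2$. Its coefficients are rational functions of the moments of $Q$ of order at most $D$.

\begin{lem}\label{quad}
If $Q$ is a probability measure on $[-R,R]$, then $d_Q-\delta_Q$ is negligible on $[-Y,Y]$, and $\Psi_Q-\psi_Q$ is negligible on $|z|\le8R$.
\end{lem}

\pf The identity
\[
d_Q(y)-\delta_Q(y)=\frac1{B_Q(y)}\int\big(x-\delta_Q(y)\big)\big(\kappa(y,x)-\varphi(y-x)\big)\,Q(dx)
\]
gives $|d_Q-\delta_Q|\le4R\,2^{-\ell}$ on $[-Y,Y]$.

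Write $\delta_Q(y)=\int xe^{xy-x^2/2}dQ\big/\int e^{xy-x^2/2}dQ$. If $|\mathrm{Im}\,y|<1/R$ and $|x|\le R$, then $\mathrm{Re}\,e^{xy}\ge|e^{xy}|/2$. So $\delta_Q$ is holomorphic in this strip and is bounded there by $2R$. Apply Fact \ref{trap} to $\chi(y)=(z-\delta_Q(y))^2\varphi(y-z)$, with $a=1/R$ and $M=(10R)^2e^{(8R+1)^2/2}$. Since $2\pi a/\tau=2\pi\ell$, the difference between $\psi_Q(z)$ and the infinite trapezoidal sum is negligible.

The nodes outside $[-Y,Y]$ are at distance at least $\ell$ from $\mathrm{Re}\,z$, so their contribution is negligible. For the other nodes we have
\begin{equation}\label{sum}
\tau\sum_i|\varphi(y_i-z)|\le2e^{32R^2}\qquad(|z|\le8R).
\end{equation}
Hence replacing $\delta_Q$ by $d_Q$ and $\varphi$ by $\kappa$ changes the sum by a negligible amount. \qed

\subsection{A family of strategic measures and a fixed point equation}

Put $p=700R^2$ and $b=e^{-903R^2}$. Let $\mathcal H$ be the complex Banach space of series $h(z)=\sum_{j\ge p}h_j(z/R)^j$ with $\|h\|=\sum|h_j|<\infty$. Note that $|h(z)|\le\|h\|$ for $|z|\le R$. Let $\mathcal H_D$ be the subspace of polynomials of degree at most $D$.

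Fix integers $0\le\nu\le58R^2$ and $1\le m\le\nu+1$. A \emph{parameter} $\theta$ consists of
\begin{itemize}
\item a real polynomial $q$ of degree $\nu$, monic in $z/R$,
\item a real polynomial $f$ of degree less than $p$,
\item real numbers $\alpha_j,\beta_j$ $(1\le j\le m)$ and $s_j$ $(1\le j<m)$. We set $s_0=-L$ and $s_m=L$.
\end{itemize}
So $\theta$ has $O(R^2)$ coordinates. Given $\theta$ and $h$, define
\begin{equation}\label{family}
\begin{gathered}
g=q\,(f+h),\qquad a_j=\int_{\alpha_j}^{\beta_j}g,\qquad S_j(x)=s_{j-1}+\frac{s_j-s_{j-1}}{a_j}\int_{\alpha_j}^xg,\\
\int\chi\,dQ_{\theta,h}=\sum_{j=1}^m\int_{\alpha_j}^{\beta_j}\chi(x)\,\rho(S_j(x))\,S_j'(x)\,dx .
\end{gathered}
\end{equation}
For a polynomial $G$, let $\Pi_qG$ be the sum of the terms of degree at least $p$ in the Euclidean quotient of $G$ by $q$. Define
\begin{equation}\label{T}
T_\theta(h)=\Pi_q\Big(1+\frac{\Psi''_{Q_{\theta,h}}}{2k^2}\Big)\in\mathcal H_D .
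\end{equation}
For $h\in\mathcal H_D$ all the integrands are polynomials, and we read (\ref{Psi}), (\ref{family}) and (\ref{T}) as rational formulas in $(\theta,h)$.

Suppose that the zeros of $q$ lie in $|z|\le2R$. Then the coefficient of $(z/R)^j$ in $\Pi_qG$ is
\[
\frac1{2\pi i}\oint_{|\zeta|=4R}\frac{G(\zeta)}{q(\zeta)}\Big(\frac R\zeta\Big)^j\frac{d\zeta}\zeta\qquad(j\ge p),
\]
because the remainder of the division contributes only negative powers of $\zeta$. This formula extends $\Pi_q$ to entire functions. Since $|q|\ge1$ on the contour,
\begin{equation}\label{tail}
\|\Pi_qG\|\le\tfrac43\,4^{-p}\max_{|\zeta|=4R}|G(\zeta)| .
\end{equation}
By the choice of $p$, the right side is at most $b/8$ whenever the maximum is at most $e^{40R^2}$.

Let $\theta^*$ be the parameter given by Theorem \ref{structure}, with $f$ equal to the part of the Taylor series of $F$ of degree less than $p$. Put $h^*=F-f$. Then $h^*=\Pi_qS'$, so $\|h^*\|\le b/8$. At $(\theta^*,h^*)$ we have $g=S'$, $S_j=S$ and $Q_{\theta^*,h^*}=Q^*$.

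\begin{lem}\label{ball}
Let $\theta=\theta^*$, let $h\in\mathcal H$ with $\|h\|<b$, and put $\lambda=e^{900R^2}\|h-h^*\|$.
\begin{itemize}
\item[(i)] On $[-R,R]$ we have $g=(1+\xi)S'$ with $|\xi|\le\lambda<1$. All $a_j$ are non-zero, and $|S_j-S|\le3R\lambda$ on $[\alpha_j,\beta_j]$.
\item[(ii)] All $B_{Q_{\theta^*,h}}(y_i)$ are non-zero, and $\|T_{\theta^*}(h)\|\le b/8$.
\item[(iii)] $\|T_{\theta^*}(h^*)-h^*\|$ is negligible.
\end{itemize}
\end{lem}

\pf (i) We have $\lambda\le2e^{-3R^2}$. Take $\xi=(h-h^*)/F$ and use the lower bound on $|F|$. Since $S'\ge0$ on $[\alpha_j,\beta_j]$, we get $|a_j/(s_j-s_{j-1})-1|\le\lambda$. Therefore $S_j'=(1+\xi_j)S'$ on this interval, with $|\xi_j|\le3\lambda$. Integrating gives $|S_j-S|\le3\lambda(s_j-s_{j-1})\le3R\lambda$.

(ii) Since $3R\lambda\le e^{-R^2}$, condition (\ref{R2}) gives $|\rho(S_j)/\rho(S)-1|\le1/8$. So $Q_{\theta^*,h}$ has a density with respect to $Q^*$ that is within $1/4$ of $1$. The function $\kappa(y_i,\cdot)$ is positive on $[-R,R]$. Hence, for $Q=Q_{\theta^*,h}$,
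\[
|B_Q(y_i)|\ge\tfrac34B_{Q^*}(y_i)>0,\qquad|A_Q(y_i)|\le\tfrac54R\,B_{Q^*}(y_i),\qquad|d_Q(y_i)|\le2R .
\]
By (\ref{sum}), $|\Psi_Q|\le400R^2e^{32R^2}$ on $|z|\le8R$. Now apply (\ref{growth}) and (\ref{tail}).

(iii) We have $T_{\theta^*}(h^*)-h^*=\Pi_q(\Psi_{Q^*}''-\psi'')/(2k^2)$. Use Lemma \ref{quad}, Cauchy's estimate and (\ref{tail}). \qed

\begin{remark}
The optimal policy may have very short pieces, or pieces on which $S'$ nearly vanishes. These can determine the conditional mean at some values of $y$. Keeping the zeros of $S'$ among the parameters makes a change in $h$ a small \emph{relative} change in the strategic measure. This is why $b$ does not depend on $n$, and why no non-degeneracy assumption is needed.
\end{remark}

\subsection{Eliminating the remaining variables}

Iterating $T_\theta$ would approximate its fixed point, but would produce rational functions of exponential degree. We use instead the power series solution of $h=t\,T_\theta(h)$.

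Let $a=\prod_ja_j$ and $c=\deg\rho+1$. With $Q=Q_{\theta,h}$, the quantities $a^cA_Q(y_i)$ and $a^cB_Q(y_i)$ are polynomials in $(\theta,h)$ for $h\in\mathcal H_D$. So on $\mathcal H_D$,
\[
T_\theta(h)=\frac{P(\theta,h)}{\Delta(\theta,h)},\qquad\Delta=\mathrm{const}\cdot a\prod_i\big(a^cB_Q(y_i)\big)^2,
\]
where $P$ is a vector of polynomials. We choose the constant so that $P$ and $\Delta$ have integer coefficients. Put $\Delta_0(\theta)=\Delta(\theta,0)$. If $\Delta_0$ is the zero polynomial, we discard the pair $(\nu,m)$.

\begin{lem}\label{series}
If $\Delta_0(\theta)\ne0$, the equation $h=t\,T_\theta(h)$ has a unique formal solution $\sum_{j\ge1}h^{(j)}(\theta)\,t^j$ with coefficients in $\mathcal H_D$. These have the form $h^{(j)}=G_j/\Delta_0^{2j-1}$, where $G_j$ is a vector of integer polynomials in $\theta$. For $j\le\ell$, their degrees and the bit lengths of their coefficients are $N^{O(1)}$, and they can be computed in time $N^{O(R^2)}$.
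\end{lem}

\pf The formulas for $P$ and $\Delta$ consist of a bounded number of nested operations, each involving $N^{O(1)}$ polynomials. The operations are sums, products, composition, differentiation, integration in one variable, and division by a monic polynomial. Each increases degrees and bit lengths at most polynomially. So $P$ and $\Delta$ have degree $N^{O(1)}$, and their coefficient norms (sums of absolute values of coefficients) are at most $2^{N^{O(1)}}$.

Substitute $\Delta_0G$ for $h$ and $\Delta_0^2t$ for $t$. The equation becomes
\begin{equation}\label{rec}
G=t\,P(\theta,\Delta_0G)-\Lambda(\theta,G)\,G,\qquad\Lambda(\theta,G)=\frac{\Delta(\theta,\Delta_0G)-\Delta_0}{\Delta_0}.
\end{equation}
Here $\Lambda$ is an integer polynomial that vanishes at $G=0$. So (\ref{rec}) determines the coefficient $G_j$ of $t^j$ from $G_1,\dots,G_{j-1}$. This gives existence, uniqueness and the stated form.

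Let $d=N^{O(1)}$ bound the degrees in $\theta$ of $\Lambda$ and of the components of $P(\theta,\Delta_0G)$. Let $M=2^{N^{O(1)}}\ge1$ bound their coefficient norms. We claim that $\deg G_j\le d(2j-1)$. Indeed, by induction, a term of $G_j$ coming from $tP$ with $i\ge0$ factors of $G$ has degree at most $d+d(2(j-1)-i)$. A term coming from $\Lambda G$ has $i\ge2$ factors, and degree at most $d+d(2j-i)$.

For the coefficients, give $t^j$ the weight $(4M^2)^{-j}$. Suppose that each component of $\sum_{i<j}G_it^i$ has weighted coefficient norm at most $1/(2M)$. Then each of the two terms on the right of (\ref{rec}) has weighted norm at most $1/(4M)$. So the bound holds for $\sum_{i\le j}G_it^i$ as well. Hence the coefficient norm of each component of $G_j$ is at most $(4M^2)^j$.

To compute $G_j$ we do not expand $P$ and $\Delta$ in the variables $h$. We evaluate their defining formulas at $h=\Delta_0\sum_{i<j}G_it^i$. Every intermediate result is then a polynomial in $O(R^2)$ variables, with degree and coefficient bit length $N^{O(1)}$. It therefore has $N^{O(R^2)}$ coefficients, and the time bound follows. \qed

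Define $\hat h(\theta)=\sum_{j=1}^{\ell}h^{(j)}(\theta)$. It is a real polynomial in $z$ whose coefficients are rational functions of $\theta$, of degree $N^{O(1)}$.

\begin{lem}\label{close}
We have $\Delta_0(\theta^*)\ne0$ and $\|\hat h(\theta^*)\|\le b/4$, and $\|\hat h(\theta^*)-h^*\|$ is negligible.
\end{lem}

\pf Lemma \ref{ball} at $h=0$ gives $\Delta_0(\theta^*)\ne0$. By the same lemma, $T=T_{\theta^*}$ is holomorphic on the ball $\|h\|<b$ and is bounded there by $b/8$. Cauchy's estimate along complex lines shows that $T$ is $\frac16$-Lipschitz on the ball $\|h\|\le b/4$.

For $|t|\le2$, the map $tT$ is therefore a $\frac13$-contraction of this smaller ball into itself. Its fixed point $h(t)$ is a uniform limit of iterates, so it is holomorphic in $|t|<2$. Its Taylor coefficients at $0$ are the $h^{(j)}(\theta^*)$, and Cauchy's estimate gives $\|h^{(j)}(\theta^*)\|\le2^{-j}b/4$. Thus $\|\hat h(\theta^*)\|\le b/4$ and $\|\hat h(\theta^*)-h(1)\|\le2^{-\ell}$. Finally $\|h(1)-h^*\|\le\frac65\|T(h^*)-h^*\|$, which is negligible by Lemma \ref{ball}(iii). \qed

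\subsection{Reduction to a semi-algebraic problem}

From here on $g$, $a_j$ and $S_j$ are evaluated at $h=\hat h(\theta)$, and $Q_\theta=Q_{\theta,\hat h(\theta)}$.

\begin{defn}
A parameter $\theta$ is \emph{admissible} if $\Delta_0(\theta)\ne0$,
\[
-R\le\alpha_1<\beta_1<\dots<\alpha_m<\beta_m\le R,\qquad s_0<\dots<s_m,
\]
and, for each $j$, $a_j>0$ and $g\ge0$ on $[\alpha_j,\beta_j]$.
\end{defn}

For admissible $\theta$, the polynomial $S_j$ is an increasing bijection from $[\alpha_j,\beta_j]$ onto $[s_{j-1},s_j]$. The inverses of these maps form a policy $\gamma_\theta:I\to[-R,R]$, and $Q_\theta$ is exactly the law of $\gamma_\theta(y^1)$. This holds whether or not the series in Lemma \ref{series} converges at $\theta$. Define
\[
\hat J(\theta)=k^2\sum_{j=1}^m\int_{\alpha_j}^{\beta_j}(x-S_j)^2\rho(S_j)\,S_j'\,dx+\int\Psi_{Q_\theta}\,dQ_\theta .
\]
Let $\hat J^*$ be the infimum of $\hat J$ over all pairs $(\nu,m)$ and all admissible $\theta$.

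\begin{lem}\label{value}
For admissible $\theta$, the difference $\hat J(\theta)-J(\gamma_\theta,\delta_{Q_\theta})$ is negligible. The parameter $\theta^*$ is admissible, and $\hat J^*-J^*$ is negligible.
\end{lem}

\pf The first claim follows from (\ref{cost}) and Lemma \ref{quad}. It shows that $\hat J^*\ge J^*$ up to a negligible amount.

Apply Lemma \ref{ball}(i) with $h=\hat h(\theta^*)$. By Lemma \ref{close}, $\lambda$ is negligible. Since $\xi$ is real and $|\xi|<1$, the polynomial $g$ has the sign of $S'$. So $\theta^*$ is admissible.

Let $s\in I$, $x=\gamma_{\theta^*}(s)$ and $s'=S(x)$. Then $|s-s'|\le3R\lambda$, and $x\in M(s')$ by Theorem \ref{structure}(ii). For $|x'|\le R$, the function $s\mapsto k^2(x'-s)^2$ is $3k^2R$-Lipschitz on $I$. Hence $k^2(x-s)^2+\psi(x)$ exceeds its minimum over $x$ by at most $18k^2R^2\lambda$. By (\ref{cost}),
\[
J(\gamma_{\theta^*},\delta_{Q_{\theta^*}})\le J(\gamma_{\theta^*},\delta^*)\le J^*+18k^2R^2\lambda .
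\]
Together with the first claim, this gives the upper bound on $\hat J^*$. \qed

\noindent\textbf{Proof of Theorem \ref{main}.}
There are $O(R^4)$ pairs $(\nu,m)$. For each of them we compute $\hat h$ by Lemma \ref{series}. We then compute, as ratios of integer polynomials, the function $g$, the numbers $a_j$, the function $\hat J$ and the moments of $Q_\theta$ of order at most $D$. All these have $O(R^2)$ variables, and degree and coefficient bit length $N^{O(1)}$, so this takes time $N^{O(R^2)}$. The denominators are products of $\Delta_0$, the $a_j$ and the $B_{Q_\theta}(y_i)$. None of them vanishes at an admissible parameter.

For rational $t$, consider the statement
\begin{equation}\label{sentence}
\text{there is an admissible $\theta$ with }\hat J(\theta)\le t .
\end{equation}
After multiplying each inequality by the square of its denominator, this has the form required in Fact \ref{renegar}. The single universal variable expresses the conditions $g\ge0$. So (\ref{sentence}) can be decided in time $N^{O(R^2)}$ when $t$ has $N^{O(1)}$ bits. For $C_0$ large we have $\hat J^*\in(-1,2)$. Bisection then finds a pair $(\nu,m)$ and a value $t=\tilde J\le\hat J^*+2^{-\ell}$ for which (\ref{sentence}) is true. By Lemma \ref{value}, $\tilde J-J^*$ is negligible.

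Next we locate the moments of $Q_\theta$ of order at most $D$, one after another, by bisection. For each moment we add to (\ref{sentence}) two inequalities that confine it to a rational interval, always choosing a half that keeps the statement true. No variable is added. With $N^{O(1)}$ decisions we obtain $N^{O(1)}$ digits of each moment, all belonging to a single admissible $\theta$ with $\hat J(\theta)\le\tilde J$.

Write $Q=Q_\theta$. Let $\tilde A,\tilde B$ be the polynomials $A_Q,B_Q$ computed from the approximate moments. On $[-Y,Y]$ we have $B_Q\ge\varphi(Y+R)/2$ and $|d_Q|\le R$. So $N^{O(1)}$ digits suffice to ensure that $\tilde B>0$ and $|\tilde\delta-d_Q|\le2^{-\ell}$ there. In particular $|\tilde\delta|\le2R$. Put
\[
\tilde\psi(z)=\tau\sum_i\big(z-\tilde\delta(y_i)\big)^2\kappa(y_i,z).
\]
By Lemma \ref{quad}, $\tilde\psi-\psi_Q$ is negligible on $[-R,R]$. So is $\psi_{\tilde\delta}-\psi_Q$, because $\tilde\delta-\delta_Q$ is negligible on $[-Y,Y]$, and $|x+w|>Y$ has negligible probability for $|x|\le R$. The policy $\tilde\gamma$ is monotone, as in (\ref{mono}), hence Borel. Up to negligible terms, (\ref{cost}) now gives
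\begin{align*}
J(\tilde\gamma,\tilde\delta)&=\int\min_{|x|\le R}\big[k^2(x-s)^2+\tilde\psi(x)\big]\rho(s)\,ds\\
&\le\int\big[k^2(\gamma_\theta(s)-s)^2+\psi_Q(\gamma_\theta(s))\big]\rho(s)\,ds=\hat J(\theta)\le\tilde J=J^* .
\end{align*}
For $C_0$ large enough, the negligible terms add up to at most $2^{-n}$. \qed

\begin{remark}
The policies are also easy to evaluate. At a rational point, $\tilde\delta$ is a ratio of two explicit polynomials. Finding $\tilde\gamma$ means minimizing one rational polynomial in one variable, which can be done to any number of digits in polynomial time.
\end{remark}

\section{Bounded and Gaussian Initial States}\label{sec:cor}

The integrand of the cost is non-negative. So if two densities of $y^1$ agree up to a factor $1\pm\eta$, the costs of each pair of policies agree up to the same factor. This transfers Theorem \ref{main} to densities that are not polynomials.

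\begin{cor}\label{bounded}
Fix rational $k,L>0$ and a probability density $\rho_0$ on $[-L,L]$ that is positive there and holomorphic in a complex neighborhood $U$ of the interval. Suppose that a rational polynomial within $2^{-j}$ of $\rho_0$ on $U$ can be computed in time $j^{O(1)}$. Then $J^*$ can be computed within $2^{-n}$, together with a $2^{-n}$-optimal pair of policies, in time $n^{O(1)}$.
\end{cor}

\pf Take $j=n+O(1)$ and divide the approximating polynomial by its integral over $I$. The resulting density $\rho$ agrees with $\rho_0$ on $I$ up to a factor $1\pm2^{-n-4}$. Since $\rho_0$ is bounded away from zero on $I$ and is uniformly continuous near $I$, one fixed $R$ satisfies (\ref{R1}) and (\ref{R2}) for all large $j$. Apply Theorem \ref{main} with $n+2$ digits. Here $N=n^{O(1)}$, and $J^*\le1$ for both densities. \qed

The hypothesis holds for the uniform density, and for a Gaussian density with rational variance truncated to $[-L,L]$.

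\begin{cor}\label{gauss}
Fix rational $k,\sigma>0$, and let $y^1$ be Gaussian with mean zero and variance $\sigma^2$. Then $J^*$ can be computed within $\varepsilon$, together with an $\varepsilon$-optimal pair of policies, in time $(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$ as $\varepsilon\to0$.
\end{cor}

\pf Let $n$ be large. Choose an integer $L=O(\sqrt n)$ with $L\ge\sqrt n$ and
\[
\E\big[(1+(y^1)^2)\,1_{\{|y^1|>L\}}\big]\le4^{-n}.
\]
Choose $R=O(\sqrt n)$ satisfying (\ref{R1}). Let $\rho$ be a Taylor polynomial of $e^{-z^2/(2\sigma^2)}$ with relative error at most $4^{-n}$ on $|z|\le L+1$, normalized on $I$. It has degree $O(n)$. On $I$ it agrees with the Gaussian density up to a factor $1+O(4^{-n})$. It satisfies (\ref{R2}), because $(L+1)e^{-R^2}\to0$.

Let $J_\rho^*$ be the optimal cost for the density $\rho$. Restricting an optimal policy for the Gaussian problem to $I$ shows that $J_\rho^*\le J^*+O(4^{-n})$. Apply Theorem \ref{main} to $\rho$, and extend $\tilde\gamma$ by zero outside $I$. Since $|\tilde\delta|\le2R$, the event $|y^1|>L$ contributes $O(R^24^{-n})$ to the cost. Hence, in the Gaussian problem,
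\[
J^*\le J(\tilde\gamma,\tilde\delta)\le J_\rho^*+O(2^{-n})\le J^*+O(2^{-n}).
\]
It follows that $|\tilde J-J^*|=O(2^{-n})$ as well. The running time is $N^{O(R^2)}=n^{O(n)}$. Take $n=\log_2(1/\varepsilon)+O(1)$. \qed

\section{Conclusion}

Witsenhausen's problem is not convex, but for a bounded initial state its non-convexity involves only finitely many moments of the strategic measure. When the density is also positive, analytic and efficiently computable, the global optimum can be found in time polynomial in the number of digits. The hardness of the discrete problem therefore does not carry over to this setting. For the original Gaussian counterexample, the running time is polynomial in $1/\varepsilon$ except for a factor $\log\log(1/\varepsilon)$ in the exponent.

Whether that factor can be removed is left open. It arises because the relevant range of a Gaussian state grows like $\sqrt{\log(1/\varepsilon)}$, and we use $O(R^2)$ parameters. It also remains to obtain practical exponents, and to treat teams with vector signals or more stages.

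\end{document}
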